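# The scaling limit of permutations sortable by two parallel stacks or by a deque is a correlated Brownian excursion

Claude

*Autonomous unpublished manuscript*

**Abstract.** A uniform stack-sortable permutation is described in the limit by the Brownian excursion. We find the corresponding limit for two further classical devices, two stacks in parallel and the double-ended queue (deque). In both cases, the canonical procedure sorting a uniform sortable permutation converges to a planar Brownian excursion. It lives in the quadrant for two stacks and in a half-plane for the deque. The two excursions have the same correlation $\rho\approx0.53$, which solves an explicit fixed-point equation. We deduce the Hausdorff limit of the diagram, and limit laws for the number of inversions and for the storage needed to sort.

The proof adapts Borga's technique of sampling a generating tree with two-dimensional labels as a centered walk with geometric steps in a cone. Here that walk does not have the uniform law. We show that, for one value of its parameter, it acquires the uniform law after its loops are resampled.

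## 1 Introduction

Knuth [17] initiated the study of permutations sortable by simple storage devices. For one stack, sortable permutations are in bijection with Dyck paths and their typical behaviour is well understood. De Bruijn, Knuth and Rice [7] found the average storage they require, and Hoffman, Rizzolo and Slivken [13] described their shape through the Brownian excursion.

We study the same question for *two stacks in parallel* and for the *deque*, which accepts inputs and outputs at both ends. These devices were investigated in the 1970s by Even and Itai [12], Pratt [19] and Tarjan [21]. Each defines a permutation class with infinite basis, and a permutation can usually be sorted in many ways.

Albert and Bousquet-Mélou [3] selected a canonical sorting procedure for two stacks and derived functional equations for the counting series. Elvey Price and Guttmann [11] did the same for the deque and analysed both series numerically. Elvey Price [10] proved that the two growth rates coincide. These works concern enumeration. We know of no earlier limit theorem, or conjectured limit, for a uniform element of either class.

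### 1.1 The limiting objects

Let $Q=\{x\ge0,\ y\ge0\}$ and $H=\{x+y\ge0\}$, and fix $\rho\in(0,1)$. Consider a planar Brownian motion whose coordinates are standard and have correlation $\rho$.

- Let $\boldsymbol{\mathcal E}_Q$ be this motion conditioned to stay in $Q$ during $[0,1]$ and to end at the origin [9, 18].
- Let $\boldsymbol{\mathcal E}_H=(\boldsymbol X,\boldsymbol Y)$ be given by $\boldsymbol X+\boldsymbol Y=\sqrt{2(1+\rho)}\,\boldsymbol e$ and $\boldsymbol X-\boldsymbol Y=\sqrt{2(1-\rho)}\,\boldsymbol B$. Here $\boldsymbol e$ is a normalized Brownian excursion and $\boldsymbol B$ is an independent Brownian motion.

For a continuous path $(X,Y):[0,1]\to H$, let $\mathcal D(X,Y)$ be the compact set of pairs $0\le s\le t\le1$ for which some $h\in\mathbb R$ satisfies
$$-X_r\le h\le Y_r\ \text{ for all }r\in[s,t],\qquad h\in\{-X_s,Y_s\},\qquad h\in\{-X_t,Y_t\}.$$

We now specify $\rho$. Let $\boldsymbol G$ satisfy $\mathbb P(\boldsymbol G=i)=\frac{1-\rho}2\big(\frac{1+\rho}2\big)^{i-1}$ for $i\ge1$. Let $\boldsymbol\xi$ be the sum of $\boldsymbol G$ independent uniform elements of $\{(1,0),(0,1)\}$, and let $\boldsymbol\xi'$ be an independent copy. Start a random walk with increments $\boldsymbol\xi-\boldsymbol\xi'$ at the origin. Let $L(\rho)$ be its expected number of visits to the origin, time $0$ included, before it leaves $Q$. The relevant correlation solves
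$$L(\rho)=2\rho.\tag{1}$$

### 1.2 Motivations and statements of the main results

Several families defined by vincular patterns are governed by correlated Brownian excursions. Borga [4] proved this for semi-Baxter and strong-Baxter permutations, which converge to skew Brownian permutons. For $|\rho|<1$ and non-trivial skewness, these permutons contain every pattern with positive density [5]. They therefore cannot be the limit of a proper class defined by classical patterns. Our results show that the excursions nevertheless govern two such classes, at a scale that permuton convergence does not detect.

The *canonical walk* of a sortable permutation of size $n$ is a lattice walk with $2n$ steps that records its canonical sorting procedure (Section 2.1). For two stacks, its coordinates are the heights of the stacks.

**Theorem 1.1.** *Equation (1) has a unique solution $\rho\in(0,1)$, and there is a constant $\varsigma>0$ with the following property. Let $\boldsymbol\sigma_n$ be uniform among the permutations of size $n$ sortable by two stacks in parallel (case $K=Q$) or by a deque (case $K=H$). Let $\boldsymbol W_n$ be its canonical walk, with the coordinates exchanged with probability $1/2$. Then, in $\mathcal C([0,1],\mathbb R^2)$,*
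$$\Big(\frac{\boldsymbol W_n(2ns)}{\varsigma\sqrt n}\Big)_{s\in[0,1]}\xrightarrow{\ d\ }\boldsymbol{\mathcal E}_K .$$

**Theorem 1.2.** *Write $\boldsymbol{\mathcal E}_K=(\boldsymbol X,\boldsymbol Y)$. The following convergences hold in distribution, jointly with that of Theorem 1.1.*

1. *In the uniform norm on $\{0\le s\le t\le1\}$,*
$$\frac{\#\{i\le ns:\boldsymbol\sigma_n(i)>nt\}}{\sqrt n}\to\varsigma\Big(\min_{[s,t]}\boldsymbol X+\min_{[s,t]}\boldsymbol Y\Big)^+.$$
2. *Let $\operatorname{inv}$ count inversions, and let $\operatorname{cap}$ be the least number of items that the device must be able to hold in order to sort. Then*
$$\frac{\operatorname{cap}(\boldsymbol\sigma_n)}{\sqrt n}\to\varsigma\max_{[0,1]}(\boldsymbol X+\boldsymbol Y),\qquad\frac{\operatorname{inv}(\boldsymbol\sigma_n)}{n^{3/2}}\to\varsigma\int_0^1(\boldsymbol X_s+\boldsymbol Y_s)\,ds.$$
3. *The diagram $\{(i/n,\boldsymbol\sigma_n(i)/n):1\le i\le n\}$ converges to $\mathcal D(\boldsymbol X,\boldsymbol Y)$ for the Hausdorff distance.*

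**Remark 1.3.** The proof identifies the growth rate of the classes as $(1+1/\rho)^2$. The known bounds $8.219$ and $8.346$ on this rate [2, 10] give $0.529<\rho<0.536$, and the numerical estimate of [11] corresponds to $\rho\approx0.5326$. We express $\varsigma$ through two expectations in (10), but we have no closed form for it.

**Remark 1.4.** The set $\mathcal D(\boldsymbol{\mathcal E}_Q)$ consists of the pairs of times identified in one of the two trees coded by $\boldsymbol X$ and $\boldsymbol Y$. Gluing these trees yields a $\gamma$-Liouville quantum gravity sphere decorated by a space-filling SLE, with $\rho=-\cos(\pi\gamma^2/4)$ [18]. So the diagram of a typical permutation sortable by two parallel stacks converges to the gluing instructions for such a sphere, with $\gamma^2\approx2.7$. This interpretation is not used below.

### 1.3 Outline of the strategy for the proofs

We start from the method of [4, Sections 4.1 and 4.2]. It reads a generating tree with two-dimensional labels as a walk, gives the steps geometric weights that make it centered, and applies limit theorems for walks in cones. In [4] the conditioned walk is exactly uniform. That fails here, because being canonical is a condition on subwalks of arbitrary length.

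We compare the two laws through the *core* of a walk, obtained by erasing its loops. The core decomposition is due to Albert and Bousquet-Mélou [3], and to Elvey Price and Guttmann [11] for the deque. We recall it in Section 2. The argument then has three steps.

- The geometric weights leave one free parameter. When it solves (1), the geometric walk and the canonical walk give the same weights to cores (Section 3).
- In both models a large walk has one macroscopic core. This is an instance of condensation in random trees [14, 15], which was used for blocks of planar maps in [1].
- We know the scaling limit of the geometric walk, but not that of its core. The two are related by convolution with a stable density. We invert this convolution by Wiener's Tauberian theorem and then insert canonical loops into the core (Section 4).

Section 5 treats the deque, and Section 6 proves Theorem 1.2.

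### 1.4 Notation and basic definitions

Random objects are bold, and $c,C$ are positive constants that may change from line to line. Walks are interpolated linearly. A walk $w$ with $|w|$ steps is rescaled as $\bar w(s)=w(|w|s)/\sqrt{|w|}$ for $s\in[0,1]$. With $\psi(x)=x/(1+|x|)$, put
$$d(f,f')=\inf_\chi\big(\|\chi-\mathrm{id}\|_\infty+\|\psi\circ f-\psi\circ f'\circ\chi\|_\infty\big),$$
where $\chi$ ranges over increasing homeomorphisms of $[0,1]$. This Skorokhod metric induces the uniform topology on $\mathcal C([0,1],\mathbb R^2)$.

A *test function* is a bounded, non-negative, $d$-uniformly continuous function of a path that is invariant under exchanging the coordinates. If $F$ is a test function, so is $f\mapsto F(\lambda f)$ for $\lambda>0$. It suffices to check Theorem 1.1 on test functions.

## 2 Permutations, canonical walks and cores

This section encodes sortable permutations by walks and decomposes those walks.

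### 2.1 Canonical walks

Walks are words in the *up steps* $\mathsf E=(1,0)$, $\mathsf N=(0,1)$ and the *down steps* $\mathsf W=(-1,0)$, $\mathsf S=(0,-1)$. The letters $\mathsf N,\mathsf S$ denote input and output on the first stack, or at the top of the deque. The letters $\mathsf E,\mathsf W$ refer to the second stack, or to the bottom of the deque. The *level* $x+y$ is the number of items stored.

A *peak* is an up step followed immediately by a down step, and $\operatorname{pk}(w)$ counts peaks. A *loop* is a word, possibly empty, whose walk from the origin stays in $Q$ and ends at the origin. A word is *canonical* if it has no factor $\mathsf{ES}$ or $\mathsf{NW}$ and all its non-empty loop factors begin with $\mathsf N$.

**Proposition 2.1** ([3, Proposition 6] and [11, Proposition 2.5], as formulated in [10]). *Reading a word as a sequence of operations gives bijections*

- *from canonical loops of length $2n$ to permutations of size $n$ sortable by two parallel stacks;*
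- *from deque walks of length $2n$ to deque-sortable permutations of size $n$.*

*Here a deque walk is a canonical walk from the origin that stays in $H$, ends at level $0$, and uses only $\mathsf N$ and $\mathsf S$ from levels $0$ and $1$.*

### 2.2 Cores

Let $K\in\{Q,H\}$. A *$K$-excursion* is a non-empty walk from the origin that stays in $K$ and returns to level $0$ for the first time at its last step. A *$K$-core* is a $K$-excursion with no proper non-empty loop factor. We write $\mathcal C_K$ for the set of $K$-cores of length at least $4$ that begin with $\mathsf N$. Every peak of such a core is $\mathsf{ES}$ or $\mathsf{NW}$.

A word is *reduced* if it has no non-empty loop factor. Proper factors of cores are reduced. A *filling* of $x=x_1\cdots x_m$ is a word
$$x_1\ell_1x_2\cdots\ell_{m-1}x_m,\qquad\ell_1,\dots,\ell_{m-1}\text{ loops}.$$
The $i$-th gap is a *peak gap* if $x_ix_{i+1}$ is a peak, and a *flat gap* otherwise.

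**Lemma 2.2.** *Every word can be written uniquely as $\ell_0x_1\ell_1\cdots x_m\ell_m$ with loops $\ell_i$ and $x_1\cdots x_m$ reduced. The $K$-excursions are exactly the fillings of $K$-cores, and each arises once. A filling of a $K$-core beginning with $\mathsf N$ is canonical if and only if all the $\ell_i$ are canonical and $\ell_i\ne\emptyset$ whenever $x_ix_{i+1}\in\{\mathsf{ES},\mathsf{NW}\}$.*

*Proof.* Suppose two loop factors occupy time intervals $[i,j]$ and $[i',j']$ with $i\le i'\le j\le j'$. Coordinatewise, $w(i')\ge w(i)=w(j)\ge w(i')$, so their union is a loop. Hence the maximal loop factors are separated by at least one letter.

Inserting a loop into a loop gives a loop, and so does deleting a loop factor from a loop. It follows that erasing the maximal loop factors leaves a reduced word, and that the $\ell_i$ in any factorization of the stated form are the maximal loop factors.

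A proper loop factor of a $K$-excursion contains neither its first nor its last letter. Apply the first statement to the word between these two letters. This gives the second statement, and shows that every proper loop factor lies inside some $\ell_i$. A non-empty loop starts with an up step and ends with a down step, so no peak straddles one of its ends. The last statement follows. ∎

A loop is a concatenation of $Q$-excursions. Each of them is a filling of its core, and we can repeat the decomposition in every gap. This associates a *forest* with each loop. Its vertices are the factors that are $Q$-excursions, and each vertex is labelled by its core.

## 3 A generating tree with geometric weights

We now introduce a random walk and tune it so that its cores have the same weights as those of canonical walks.

### 3.1 The succession rule and the associated walk

Cut a sequence of operations into *rounds*, each made of a non-empty run of up steps followed by a non-empty run of down steps. Adding one round at a time gives a generating tree with root label $(0,0)$ and succession rule
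$$(h,k)\to(h+i-i',\,k+j-j')\quad\text{with multiplicity }\tbinom{i+j}{i}\tbinom{i'+j'}{i'},$$
where $i+j\ge1$, $i'+j'\ge1$ and the new label lies in $K$. For $\rho\in(0,1)$ set
$$u=\frac{1+\rho}4,\qquad b=\Big(\frac{1-2u}{2u}\Big)^2<1,\qquad\omega_{\rm geo}(w)=u^{|w|}b^{\operatorname{pk}(w)}.$$

The weight $\omega_{\rm geo}$ is a probability measure on rounds. Under it, the two runs have independent lengths distributed as $\boldsymbol G$, and the displacement is $\boldsymbol\xi-\boldsymbol\xi'$. The mean length of a round is $\tau=2/(1-2u)$. The sum and the difference of the coordinates of $\boldsymbol\xi$ have variances $2u/(1-2u)^2$ and $1/(1-2u)$. Hence the displacement has correlation $4u-1=\rho$.

A concatenation of rounds stays in $K$ if and only if it lies in $K$ at the end of each round. So loops have total weight $L=L(\rho)$. Let $f_K$ be the total weight of $K$-excursions, so that $L=1/(1-f_Q)$. When a descending run reaches level $0$, it stops there with probability $1-2u$. Since the level is recurrent,
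$$f_Q\le f_H=1-2u=\frac{1-\rho}2.\tag{2}$$

**Lemma 3.1.** *Equation (1) has a solution in $(1/2,2/3)$.*

*Proof.* The walk leaves $Q$ almost surely. So both $f_Q$ and $1-f_Q$ are countable sums of non-negative continuous functions of $\rho$. Both are therefore lower semicontinuous, and $L$ is continuous. We have $L(1/2)>1$, and (2) gives $L(2/3)\le6/5<4/3$. ∎

From now on $\rho\in(0,1)$ is any solution of (1). Put
$$p=\frac{\pi}{\arccos(-\rho)}\in(1,2),\qquad\beta_Q=1+p,\qquad\beta_H=\frac32.$$
Let $Z^{\rm geo}_Q(k;F)$ be the sum of $\omega_{\rm geo}(w)F(\bar w)$ over loops with $k$ peaks. Let $Z^{\rm geo}_H(k;F)$ be the same sum over $H$-excursions with $k$ peaks.

**Proposition 3.2.** *There are constants $c_K>0$ such that, for every test function $F$,*
$$k^{\beta_K}Z_K^{\rm geo}(k;F)\to c_K\,\mathbb E\Big[F\big(\boldsymbol{\mathcal E}_K/\sqrt{2(1-\rho)}\big)\Big].$$

*Proof.* The increment $\boldsymbol\xi-\boldsymbol\xi'$ is centered, has exponential moments and charges every point of $\mathbb Z^2$. For such a walk, the probability of staying in $Q$ for $k$ steps and ending at the origin is asymptotic to $c\,k^{-1-p}$ [8, Theorem 6]. Conditioned on this event, with coordinates normalized to unit variance, the rescaled walk converges to $\boldsymbol{\mathcal E}_Q$ [9]. Both results are applied to the walk started from $(1,1)$ in the open quadrant.

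In dimension one, the probability of staying positive until a return to $0$ at time $k$ is asymptotic to $c\,k^{-3/2}$, and the conditioned walk converges to the Brownian excursion [6]. We apply this to the level. Given the sequence of levels, the difference of the two coordinates is a simple random walk when read letter by letter. This gives the limit for $K=H$.

It remains to measure time in letters. Except with superpolynomially small probability, the first $j$ rounds have total length $\tau j+o(k)$ uniformly in $j\le k$, and no round is longer than $\log^2k$. So these properties survive the conditioning. The variances per letter of the sum and of the difference of the coordinates are $(1+\rho)/(1-\rho)$ and $1$, which gives the stated normalization. ∎

### 3.2 The two models have the same cores

Define
$$v=uL,\qquad a=\frac{L-1+b}{L}\in(0,1),\qquad\nu(x)=v^{|x|}a^{\operatorname{pk}(x)}.$$
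A flat gap can be filled with total weight $L$. A peak gap can be filled with total weight $L-1+b=aL$, since a non-empty loop destroys the peak. Hence the fillings of $x$ have total $\omega_{\rm geo}$-weight $\nu(x)/L$. Summing over cores, and separating those of length $2$, gives
$$L-1=Lf_Q=2\big(v^2a+\nu(\mathcal C_Q)\big),\qquad Lf_H=2\big(2v^2a+\nu(\mathcal C_H)\big).\tag{3}$$

For canonical words we use
$$z=\frac\rho{1+\rho},\qquad P=\frac{(1+\rho)^2}2,\qquad\omega_{\rm can}(w)=z^{|w|}\mathbf 1_{\{w\text{ canonical}\}}.$$
The relation $P=1/(2(1-z)^2)$ is the one predicted at the critical point in [3, 11]. Since $1-b=4\rho/(1+\rho)^2$, equation (1) gives $v=zP$ and $a=1-1/P$. With (3), it also gives
$$v^2+\nu(\mathcal C_Q)=v^2(1-a)+\frac{L-1}2=\frac{\rho^2}2+\rho-\frac12=P-1.\tag{4}$$

For $\star\in\{\mathrm{geo},\mathrm{can}\}$, let $\boldsymbol\ell_\star$ be a random loop with law proportional to $\omega_\star$. Write $\operatorname{ht}(\ell)$ for the maximal level of a loop $\ell$.

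**Proposition 3.3.** *Canonical loops have total weight $P$, and the fillings of $x\in\mathcal C_K$ have total $\omega_{\rm can}$-weight $\nu(x)/P$. In both models:*

1. *the forest of $\boldsymbol\ell_\star$ is a subcritical Galton–Watson forest with a geometric number of roots;*
2. *the length of the core of a vertex has finite moments of all orders $q<p$;*
3. *$\mathbb E|\boldsymbol\ell_\star|<\infty$ and $\mathbb E[\operatorname{ht}(\boldsymbol\ell_\star)^2]<\infty$.*

*Proof.* We begin with the geometric model. By Proposition 3.2, $\boldsymbol\ell_{\rm geo}$ has $k$ rounds with probability $O(k^{-1-p})$. Except with superpolynomially small probability, $k$ independent rounds have total length at most $Ck$ and maximal level at most $\sqrt k\log k$. This proves (3), and shows that $|\boldsymbol\ell_{\rm geo}|$ has moments of all orders $q<p$. Claim (2) follows.

Given the core of a vertex, its gaps are filled independently, so the forest is a Galton–Watson forest. A flat gap has on average $L-1$ children, and a peak gap has $(L-1)/a$. A $Q$-core $x$ occurs with probability $\nu(x)/(L-1)$. The mean offspring is therefore $2(v^2+\Sigma)$, where
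$$\Sigma=\sum_{x\in\mathcal C_Q}\nu(x)\big(|x|-1-\operatorname{pk}(x)+\operatorname{pk}(x)/a\big).$$
The forest has at most $|\boldsymbol\ell_{\rm geo}|$ vertices, so its expected size is finite. Hence $2(v^2+\Sigma)<1$.

For the canonical model, build a random loop recursively. It consists of $j$ independent $Q$-excursions with probability $(1-a)a^j$. The core of each is $\mathsf{NS}$ with probability $v^2/(P-1)$, and is $x\in\mathcal C_Q$ with probability $\nu(x)/(P-1)$. These probabilities sum to one by (4). Fill the gaps with independent copies of the loop, conditioned to be non-empty in the gaps of type $\mathsf{ES}$ or $\mathsf{NW}$.

Unconditioned gaps have on average $P-1$ children, and conditioned gaps have $(P-1)/a$. The mean offspring is thus $\mathfrak m=v^2+\Sigma<1/2$, and the construction terminates almost surely.

Lemma 2.2 and induction on the length show that each canonical loop $\ell$ is produced with probability $z^{|\ell|}/P$, and that no other loop is produced. Hence canonical loops have total weight $P$. The fillings of $x\in\mathcal C_K$ with $|x|=m$ and $r$ peaks then weigh $z^mP^{m-1-r}(P-1)^r=\nu(x)/P$.

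On $\mathcal C_Q$ the core laws of the two models are proportional. So canonical cores satisfy (2), and their heights have a finite second moment. The expected sum of the squared core heights in generation $i$ is $C\mathfrak m^i$. The height of the loop is at most the sum over $i$ of the largest core height in generation $i$. Minkowski's inequality now gives $\mathbb E[\operatorname{ht}(\boldsymbol\ell_{\rm can})^2]<\infty$. Finally, $|\boldsymbol\ell_{\rm can}|$ is the sum of the core lengths, so it has finite mean. ∎

### 3.3 Large vertices and their contexts

Define the *size* $\|w\|$ as $\operatorname{pk}(w)$ in the geometric model and as $|w|/2$ in the canonical model. Given $\delta>0$ and $n$, call a vertex *large* if its core has length at least $\delta n$. Let $B(\ell)$ be the number of large vertices of $\ell$.

**Lemma 3.4.** *In both models, if $\delta$ is small enough, then $\mathbb P(|\boldsymbol\ell_\star|\ge n,\ B(\boldsymbol\ell_\star)=0)=O(n^{-3})$.*

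*Proof.* Explore the forest in depth-first order. The pairs $(\boldsymbol m_i,\boldsymbol D_i)$, giving the core length and the number of children, are the initial terms of an i.i.d. sequence. Choose $\eta>0$ such that $\boldsymbol V_i=\boldsymbol D_i-1+\eta\boldsymbol m_i$ has negative mean. It has a finite moment of some order $q>1$.

The sum of the $\boldsymbol V_i$ over the forest equals $\eta|\boldsymbol\ell_\star|$ minus the number of roots. On our event it is therefore at least $\eta n/2$, up to an exponentially small probability. By Lemma A.1, there is $\varepsilon>0$ such that, up to probability $O(n^{-3})$, this forces $\boldsymbol V_i>\varepsilon n$ at some vertex.

Given the core, $\boldsymbol D_i$ is a sum of $\boldsymbol m_i-1$ independent variables with uniformly exponential tails. So for small $\delta$, the event $\{\boldsymbol m_i<\delta n,\ \boldsymbol V_i>\varepsilon n\}$ has exponentially small probability. The expected number of vertices is finite, and a union bound concludes. ∎

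A loop with a marked vertex has the form $w'\ell w''$, where $\ell$ is a $Q$-excursion and $w'w''$ is a loop. We call $\mathfrak c=(w',w'')$ its *context*. No peak straddles an end of $\ell$, and replacing $\ell$ by another $Q$-excursion does not change the first letters of the vertices outside $\ell$. Hence, in both models, there are functions $\tilde\omega$ and $j$ such that
$$\omega_\star(w'\ell w'')=\tilde\omega(\mathfrak c)\,\omega_\star(\ell),\qquad\|w'\ell w''\|=j(\mathfrak c)+\|\ell\|.\tag{5}$$

We will use two facts. First, $\sum_{\mathfrak c}\tilde\omega(\mathfrak c)<\infty$, because the expected number of vertices is finite. Second, in any loop all large vertices but at most one have a context with at least $\delta n$ letters. Indeed, at most one of them is an ancestor of all the others.

## 4 Probabilistic results

In this section we pass from the geometric walk to its core, and from the core to the canonical walk.

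### 4.1 The peaks of a core are evenly spread

**Lemma 4.1.** *There is a constant $\phi\in[0,1/2]$ with the following property. Call a core $x$ of length $m$ regular if*
$$|\operatorname{pk}(x_1\cdots x_j)-\phi j|\le\sqrt m\log^2m\quad\text{for all }j<m.$$
*Then the total $\nu$-weight of the irregular $K$-cores of length $m$ decays faster than any power of $m$.*

*Proof.* Let $\omega_\lambda$ be the geometric weight with $u$ replaced by $ue^\lambda$ and $b$ by the corresponding value $b_\lambda$. We claim that, uniformly for small $|\lambda|$, the fillings of all reduced words of length $j$ have total $\omega_\lambda$-weight $O(j^2)$.

Read letter by letter, the rounds form a Markov chain. It keeps its direction, up or down, with probability $2ue^\lambda$, and chooses the coordinate by a fair coin. Started from a uniform letter, it begins with a given word $w$ with probability at least $c\,\omega_\lambda(w)$.

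The fillings in question are distinct by Lemma 2.2. They stay at level at least $-j$ and end at level at most $j$. Their total weight is thus at most $C$ times the expected time that the level spends in $[-j,j]$ before it first goes below $-j$. The level plus a suitable multiple of its last increment is a martingale with bounded increments and constant positive conditional variance. The gambler's ruin estimates then bound this expected time by $O(j^2)$, which proves the claim.

We have $\log(b_\lambda/b)=-\tau\lambda+O(\lambda^2)$. Let $\Delta(x)$ be the mean of $|w|-\tau\operatorname{pk}(w)$ over the fillings $w$ of $x$, under the normalized weight $\omega_{\rm geo}$. Jensen's inequality, applied for each $x$, gives
$$\sum_{x\text{ reduced},\ |x|=j}\nu(x)\,e^{\lambda\Delta(x)}\le Cj^2e^{C\lambda^2j}.\tag{6}$$
Put $\Theta=\sum_\ell\omega_{\rm geo}(\ell)(|\ell|-\tau\operatorname{pk}(\ell))$, where the sum runs over loops. Then $\Delta(x)=d_0j+(d_1-d_0)\operatorname{pk}(x)+O(1)$, with
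$$d_0=1+\frac\Theta L,\qquad d_1=1+\frac{\Theta-b\tau}{L-1+b}.$$

We check that $d_0\ne d_1$. If $d_0=0$, then $d_1=(b-1-b\tau)/(L-1+b)<0$. If $d_0=d_1\ne0$, then (6) with a small fixed $\lambda$ shows that the weight of reduced words decays exponentially in $j$. The number of peaks of a geometric $H$-excursion would then have finite mean, contradicting Proposition 3.2.

Set $\phi=d_0/(d_0-d_1)$, so that $\Delta(x)=(d_1-d_0)(\operatorname{pk}(x)-\phi j)+O(1)$. Take $\lambda=\pm m^{-1/2}$ in (6). The reduced words of length $j<m$ with $|\operatorname{pk}(x)-\phi j|>\sqrt m\log^2m$ then have weight at most $Cm^2e^{-c\log^2m}$.

An irregular core consists of such a prefix followed by a reduced suffix. Since $a<1$, its weight is at most the product of their weights. The suffixes of a given length have total weight $O(m^2)$, by (6) with $\lambda=0$. Summing over $j$ gives the stated decay.

Finally, the weight of $H$-cores does not decay superpolynomially, again by Proposition 3.2. So arbitrarily long regular cores exist, and $\phi\in[0,1/2]$. ∎

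### 4.2 Filling a given core

Fix a model $\star$. For $x\in\mathcal C_K$, let $\boldsymbol w_x$ be a filling of $x$ drawn proportionally to $\omega_\star$, and let $\boldsymbol T_x=\|\boldsymbol w_x\|$. The inserted loops are independent. In flat gaps they have the law of $\boldsymbol\ell_\star$. In peak gaps they have this law with the mass of the empty loop changed.

By Lemma 4.1 there are constants $\alpha=\alpha_\star>0$ and $\kappa=\kappa_\star\ge1$ such that the following holds for regular $x$ of length $m$, with errors $O(\sqrt m\log^2m)$. The mean of $\boldsymbol T_x$ is $\alpha m$, and the mean length of the filling of $x_1\cdots x_j$ is $\kappa j$. The errors are $o(m^{1/p})$ because $p<2$. We write $F_\star(f)=F(f/\sqrt{\kappa_\star})$.

Consider the tail condition
$$\mathbb P(\|\boldsymbol\ell_\star\|>n)\sim Cn^{-p}.\tag{T}$$
It holds in the geometric model by Proposition 3.2. We prove it for the canonical model in Section 4.5.

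**Lemma 4.2.** *Assume (T). There is a centered $p$-stable density $g=g_\star$ such that, uniformly in $n$ and in regular $x$ of length $m\to\infty$, and with $s=(n-\alpha m)/m^{1/p}$,*
$$\mathbb P(\boldsymbol T_x=n)\le Cm^{-1/p}(1+|s|)^{-p},\tag{7}$$
$$m^{1/p}\,\mathbb E\big[F(\bar{\boldsymbol w}_x);\boldsymbol T_x=n\big]=F_\star(\bar x)\,g(s)+o(1)\tag{8}$$
*for every test function $F$.*

Since $1<p<2$, the density $g$ is continuous and positive, and its Fourier transform has no zero.

*Proof.* Up to a deterministic term, $\boldsymbol T_x$ is a sum of independent contributions of the gaps. These have two possible laws, both with tails asymptotic to multiples of $n^{-p}$. The contribution of a flat gap takes the values $0$ and $1$ with positive probability. Apply Gnedenko's local limit theorem [16, Theorem 4.2.1] to the flat gaps, and the stable limit theorem to the peak gaps. Convolving gives (8) for $F=1$.

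Split the gaps into a first and a second half. Two peaks cannot occupy consecutive gaps, so each half contains at least $cm$ flat gaps. Its total therefore has point probabilities $O(m^{-1/p})$. Consequently, for any event $\mathcal A$ that depends on only one half,
$$\mathbb P(\mathcal A,\ \boldsymbol T_x=n)\le Cm^{-1/p}\,\mathbb P(\mathcal A).\tag{9}$$
If $\boldsymbol T_x=n$ and $|s|$ is large, then one half deviates from its mean by at least $|s|m^{1/p}/3$. Truncating at this value and applying Chebyshev's inequality bounds that probability by $C|s|^{-p}$. So (9) gives (7).

Fix $\varepsilon>0$. By Proposition 3.3(3), the following holds in each half with probability tending to one. All inserted loops have height at most $\varepsilon\sqrt m$, and all partial sums of their lengths lie within $\varepsilon m$ of their means. By (9), failure of these properties contributes $o(m^{-1/p})$ to the expectation in (8). When they hold, matching each letter of $x$ with its position in $\boldsymbol w_x$ gives $d(\bar{\boldsymbol w}_x,\bar x/\sqrt\kappa)\le C\varepsilon+o(1)$. This proves (8). ∎

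**Corollary 4.3.** *For $y\ge1$ we have $\nu\{x\in\mathcal C_K:y\le|x|\le y+y^{1/p}\}\le Cy^{1/p-\beta_K}$. Hence $\nu\{x\in\mathcal C_K:|x|\ge y\}\le Cy^{1-\beta_K}$.*

*Proof.* Work in the geometric model, with $y$ large and $k=\lfloor\alpha y\rfloor$. By (8), each regular core in the window satisfies $\mathbb P(\boldsymbol T_x=k)\ge cy^{-1/p}$. On the other hand,
$$\sum_{x\in\mathcal C_K}\nu(x)\,\mathbb P(\boldsymbol T_x=k)\le L\,Z^{\rm geo}_K(k;1)\le Ck^{-\beta_K}.$$
Irregular cores are negligible by Lemma 4.1. ∎

### 4.3 Reduction to one large core

For a test function $F$, define a measure on $\mathbb R$ by
$$\Lambda^F_{K,y}=y^{\beta_K-1/p}\sum_{x\in\mathcal C_K,\ |x|\ge y/2}\nu(x)F(\bar x)\,\delta_{(|x|-y)/y^{1/p}}.$$
*This measure does not depend on the model.* By Corollary 4.3, its mass on unit intervals is bounded uniformly in $y\ge1$.

An *arch* is a canonical $H$-excursion beginning with $\mathsf N$. Let $Z_Q^{\rm can}(n;F)$ and $Z_H^{\rm can}(n;F)$ be the sums of $\omega_{\rm can}(w)F(\bar w)$ over loops and over arches of size $n$, respectively.

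**Proposition 4.4.** *Assume (T). If $K=H$, assume also that $\mathbb P(\|\boldsymbol\ell_\star\|=n)=O(n^{-1-p})$. There is $\theta=\theta_{K,\star}>0$ such that, for every test function $F$ and with $y=n/\alpha$,*
$$y^{\beta_K}Z^\star_K(n;F)=\theta\int g(-\alpha s)\,\Lambda^{F_\star}_{K,y}(ds)+o(1).$$

*Proof.* Write $\beta=\beta_K$, and fix a small $\delta<1/(2\alpha)$.

*Step 1: large cores.* For $j\ge0$, put
$$I_n(j;F)=\sum_{x\in\mathcal C_K,\ |x|\ge\delta n}\nu(x)\,\mathbb E\big[F(\bar{\boldsymbol w}_x);\boldsymbol T_x=n-j\big].$$
Irregular cores contribute $O(n^{-3})$. By (7) and Corollary 4.3, cores longer than $2y$ contribute $O(y^{1-\beta}y^{1-p-1/p})$. This is $o(y^{-\beta})$ because $p+1/p>2$.

Cut $[\delta n,2y]$ into windows of length $y^{1/p}$. A window at distance $iy^{1/p}$ from $(n-j)/\alpha$ contributes $O(y^{-\beta}(1+i)^{-p})$, which is summable in $i$. Hence $\sup_jI_n(j;1)=O(n^{-\beta})$. Applying (8) in the central windows gives, for each fixed $j$,
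$$y^\beta I_n(j;F)=\int g(-\alpha s)\,\Lambda^{F_\star}_{K,y}(ds)+o(1).$$

The $K$-excursions of size $n-j$ with a large core contribute $\theta_0I_n(j;F)$ to the weighted sum. Here $\theta_0=2/L$ in the geometric model, by symmetry. In the canonical model, where we count those beginning with $\mathsf N$, we have $\theta_0=1/P$.

*Step 2: the quadrant.* Adding a fixed context to a long word $\ell$ changes $F(\bar\ell)$ by $o(1)$. So (5), Step 1 and dominated convergence give
$$\sum_{\|\ell\|=n}\omega_\star(\ell)B(\ell)F(\bar\ell)=\theta_0\Big(\sum_{\mathfrak c}\tilde\omega(\mathfrak c)\Big)I_n(0;F)+o(n^{-\beta}).$$

It remains to remove the factor $B(\ell)$. Loops with $B=0$ weigh $O(n^{-3})$ by Lemma 3.4, and $\beta<3$. The sum of $\omega_\star(\ell)(B(\ell)-1)^+$ over loops of size $n$ is at most $\theta_0\sup_jI_n(j;1)$ times the weight of the contexts with at least $\delta n$ letters. That weight tends to $0$, so this error is $o(n^{-\beta})$.

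*Step 3: the half-plane.* We must show that cores of length $m<\delta n$ contribute $o(n^{-3/2})$. Subtract a large constant from the contribution of each gap, so that Lemma A.1 applies. For small $\delta$, it shows that the event $\boldsymbol T_x=n$ requires some gap to contribute more than $\varepsilon n$, up to probability $O(n^{-3})$.

Conditioning on the other gaps and using the additional assumption gives $\mathbb P(\boldsymbol T_x=n)\le Cmn^{-1-p}$. The same bound holds for cores of length $2$. By Corollary 4.3, $\sum_{|x|\le n}|x|\nu(x)=O(\sqrt n)$. The total contribution is therefore $O(n^{-1/2-p})=o(n^{-3/2})$. ∎

### 4.4 The scaling limit of cores

**Proposition 4.5.** *Put $\varsigma_0^2=\kappa_{\rm geo}/(2(1-\rho))$. There are constants $c'_K>0$ such that, for every test function $F$,*
$$\Lambda^F_{K,y}\to c'_K\,\mathbb E[F(\varsigma_0\boldsymbol{\mathcal E}_K)]\cdot\mathrm{Leb}\quad\text{vaguely, as }y\to\infty.$$

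*Proof.* Work in the geometric model, where both assumptions of Proposition 4.4 hold. Apply Propositions 3.2 and 4.4 to the test function $F(\sqrt{\kappa_{\rm geo}}\,\cdot)$. As $y\to\infty$ along $\mathbb N/\alpha$, we obtain
$$\int g(-\alpha s)\,\Lambda^F_{K,y}(ds)\to M:=c\,\mathbb E[F(\varsigma_0\boldsymbol{\mathcal E}_K)],$$
where $c>0$ does not depend on $F$.

The measures are vaguely precompact. Let $\Lambda$ be a limit along an arbitrary sequence $y_i\to\infty$. Fix $t\in\mathbb R$ and choose $y_i'\in\mathbb N/\alpha$ with $y_i'=y_i+ty_i^{1/p}+O(1)$. Then $\Lambda^F_{K,y'_i}$ converges vaguely to $\Lambda$ translated by $-t$. The masses of unit intervals are uniformly bounded, and $g(s)\le C(1+|s|)^{-p}$ by Lemma 4.2. We may therefore pass to the limit:
$$\int g(\alpha(t-s))\,\Lambda(ds)=M\qquad\text{for all }t\in\mathbb R.$$

Thus the convolution of $\Lambda-\alpha M\cdot\mathrm{Leb}$ with $g(\alpha\,\cdot)$ is zero. For a continuous compactly supported $\varphi$, the function $h=(\Lambda-\alpha M\cdot\mathrm{Leb})*\varphi$ is bounded and continuous, and it satisfies $h*g(\alpha\,\cdot)=0$.

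Wiener's theorem [20, Chapter 9] states that the translates of an integrable function whose Fourier transform has no zero span a dense subspace of $L^1(\mathbb R)$. So $h=0$. Since $\varphi$ is arbitrary, $\Lambda=\alpha M\cdot\mathrm{Leb}$. ∎

### 4.5 The limit for two stacks in parallel

We first prove (T) for the canonical model. Take $F=1$ in Proposition 4.5 and sum over consecutive windows. This gives
$$\nu\{x\in\mathcal C_Q:|x|>y\}\sim c\,y^{-p}.$$
By the weak law of large numbers, $\boldsymbol T_x/|x|\to\alpha$ in probability, uniformly over regular $x$. So for small $\delta$ the quantity
$$J_n(j)=\sum_{x\in\mathcal C_Q,\ |x|\ge\delta n}\nu(x)\,\mathbb P(\boldsymbol T_x>n-j)$$
is $O(n^{-p})$ uniformly in $j$, and is asymptotic to $c\,(n/\alpha)^{-p}$ for each fixed $j$. By (5) and dominated convergence,
$$\sum_{\|\ell\|>n}\omega_{\rm can}(\ell)B(\ell)=\frac1P\sum_{\mathfrak c}\tilde\omega(\mathfrak c)J_n(j(\mathfrak c))\sim Cn^{-p}.$$
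The factor $B(\ell)$ can be removed as in Step 2 above, with $J_n$ in place of $I_n$. That argument uses only Section 3.3 and the uniform bound, so (T) follows.

*Proof of Theorem 1.1 for $K=Q$.* Propositions 4.4 and 4.5 now apply to the canonical model. Set
$$\varsigma^2=\frac{2\varsigma_0^2}{\kappa_{\rm can}}=\frac{\kappa_{\rm geo}}{(1-\rho)\,\kappa_{\rm can}}.\tag{10}$$
For $K=Q$ and a constant $c''_K>0$, we obtain
$$n^{\beta_K}Z^{\rm can}_K(n;F)\to c''_K\,\mathbb E\big[F(\varsigma\boldsymbol{\mathcal E}_K/\sqrt2)\big].\tag{11}$$
All canonical loops of size $n$ have the same weight $z^{2n}$. Dividing (11) by its case $F=1$ and using Proposition 2.1 proves the convergence.

The case $F=1$ also shows that the class has growth rate $z^{-2}=(1+1/\rho)^2$. This holds for every solution $\rho\in(0,1)$ of (1), so the solution is unique. ∎

## 5 The case of the deque

The same cores control the deque. By (11) for $K=Q$, we have $\mathbb P(\|\boldsymbol\ell_{\rm can}\|=n)=O(n^{-1-p})$. So Propositions 4.4 and 4.5 also give (11) for $K=H$, with the same $\varsigma$. In particular, a uniform arch has the required scaling limit. We show that a large deque walk consists of one arch and a bounded remainder.

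*Proof of Theorem 1.1 for $K=H$.* Cut a deque walk at its visits to level $0$, and then at its visits to level $1$. It becomes a sequence of *blocks* $\mathsf Nw_1\cdots w_j\mathsf S$, where $j\ge0$ and the $w_i$ are arches.

Conversely, every such sequence is a deque walk. No factor $\mathsf{ES}$ or $\mathsf{NW}$ occurs at a junction. A non-empty loop factor starting at level $0$ or $1$ begins with $\mathsf N$, and any other lies inside an arch.

The core of an arch is $\mathsf{NS}$, $\mathsf{NW}$ or an element of $\mathcal C_H$. By (2) and (3), arches have total weight
$$A=\frac{v^2+v^2a+\nu(\mathcal C_H)}P=z^2+\frac{Lf_H}{2P}=\frac{\rho}{(1+\rho)^2}<1.$$
Blocks then have total weight $z^2/(1-A)=\rho^2/(1+\rho+\rho^2)<1$.

We can therefore sample a deque walk proportionally to $z^{|w|}$. Its number of blocks and its number $\boldsymbol j$ of arches have exponential tails. Given the numbers of arches in the blocks, the arches are i.i.d. Each has size $n$ with probability asymptotic to $c\,n^{-3/2}$. In particular, the whole walk has size $n$ with probability at least $c\,n^{-3/2}$.

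Let $\boldsymbol R$ be the size outside a largest arch, and let $\boldsymbol R'$ be the size outside the first arch. Suppose the walk has size $n$ and at most $n/2$ blocks. Then a largest arch has size at least $n/(2\boldsymbol j)$. Summing over its position and conditioning on everything else gives
$$\mathbb P(\text{size}=n,\ \boldsymbol R>r)\le Cn^{-3/2}\,\mathbb E\big[\boldsymbol j^{5/2};\boldsymbol R'>r\big]+O(e^{-cn}).$$
The expectation tends to $0$ as $r\to\infty$. So $\boldsymbol R$ is tight conditionally on the size being $n$.

On $\{\boldsymbol R\le r\}$, for large $n$ and given the rest of the walk, the largest arch is uniform among arches of size $n-\boldsymbol R$. The result follows from (11) for $K=H$. ∎

## 6 From walks to permutations

*Proof of Theorem 1.2.* By Skorokhod's theorem, we may assume that the convergence in Theorem 1.1 is almost sure. When the walk is at $(x,y)$, place the stored items in the unit cells of $[-x,y]$. This represents both devices, and each item keeps its cell until it is output. The number of items stored throughout a time interval is therefore the positive part of the sum of the two coordinate minima over that interval.

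The level is $O(\sqrt n)$. So the $i$-th input and the $i$-th output both occur at time $2i+O(\sqrt n)$. The $i$-th item to enter is the $\boldsymbol\sigma_n(i)$-th to leave.

(1) For $k\le l$, the set $\{i\le k:\boldsymbol\sigma_n(i)>l\}$ consists of the items stored from the $k$-th input until after the $l$-th output. The claim follows from the formula above.

(2) Just before item $i$ leaves, any sorting procedure stores at least $i-\boldsymbol\sigma_n(i)+1$ items. At a peak of the canonical walk, the item just input is output, so equality holds there. Applying this at a highest peak shows that $\operatorname{cap}(\boldsymbol\sigma_n)$ is the maximal level of the canonical walk. This gives the first limit.

Inversions are the pairs $i<j$ such that item $i$ is stored during the whole lifetime of item $j$. The lifetimes sum to $O(n^{3/2})$, so only $O(\sqrt n/\varepsilon)$ items live longer than $\varepsilon n$. These account for $O(n/\varepsilon)$ inversions as item $j$.

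For any other item $j$, the number of such $i$ differs from the level at its input by at most $1$ plus the oscillations of the two coordinates over its lifetime. Sum over $j$, and let $n\to\infty$ and then $\varepsilon\to0$. This gives the second limit.

(3) An item occupies an extreme cell when it enters and when it leaves. So every limit of diagram points lies in $\mathcal D(\boldsymbol X,\boldsymbol Y)$. Conversely, all but $o(n)$ items have lifetime $o(n)$, so every point of the diagonal is a limit of diagram points. It remains to treat $(s,t)\in\mathcal D(\boldsymbol X,\boldsymbol Y)$ with $s<t$. Let $h$ be an associated value.

Suppose first that $0<s<t<1$. Call a time in $(0,1)$ *critical* if it is a local minimum of $\boldsymbol Y$ or a local maximum of $-\boldsymbol X$, and give it the corresponding value. Almost surely all these values are distinct. Indeed, this holds for a correlated Brownian motion whose starting point has a density, and on compact subintervals of $(0,1)$ the law of $\boldsymbol{\mathcal E}_K$ is absolutely continuous with respect to that of such a motion.

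So at most one critical time has value $h$. Any contact of $\boldsymbol Y$ or $-\boldsymbol X$ with $h$ inside $(s,t)$ is such a time. Exchange the coordinates and replace $h$ by $-h$ if necessary. We may then assume that $-\boldsymbol X<h$ on $(s,t)$, and that neither $s$ nor $t$ is a local minimum of $\boldsymbol Y$ with value $h$.

Fix a small $\varepsilon>0$ and take $h'<h$ close enough to $h$. Then $-\boldsymbol X<h'<\boldsymbol Y$ on $[s+\varepsilon,t-\varepsilon]$. Moreover, $h'\notin[-\boldsymbol X_r,\boldsymbol Y_r]$ for some $r$ within $\varepsilon$ of $s$, and likewise for $t$. To see this, note that if the contact at $s$ is with $-\boldsymbol X$, we can take $r=s$. If it is with $\boldsymbol Y$, then $\boldsymbol Y$ takes values below $h$ just before $s$. The argument at $t$ is the same.

These conditions are open in the uniform topology. For large $n$, the cell containing $h'\varsigma\sqrt n$ therefore holds an item whose rescaled input and output times are within $\varepsilon$ of $s$ and $t$.

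Suppose finally that $s=0$ or $t=1$. In the quadrant both coordinates are positive on $(0,1)$, so $h=0$ and $(s,t)=(0,1)$. The same conclusion then follows by taking a small $h'>0$.

In the half-plane this case does not occur, because $\boldsymbol Y$ goes below $\boldsymbol Y_0$ arbitrarily close to time $0$, and below $\boldsymbol Y_1$ arbitrarily close to time $1$. Indeed, $\boldsymbol e(r)/\sqrt r$ is tight as $r\to0$, so it stays bounded along some sequence $r_k\to0$ depending only on $\boldsymbol e$. By independence, $\limsup_k\boldsymbol B(r_k)/\sqrt{r_k}=\infty$. Time reversal gives the statement at $1$.

Both inclusions are proved, and Hausdorff convergence follows by compactness. ∎

## A A truncation bound

The following estimate is of Fuk–Nagaev type.

**Lemma A.1.** *Let $\boldsymbol V_1,\boldsymbol V_2,\dots$ be independent, with $\mathbb E\boldsymbol V_i\le-\eta<0$ and $\mathbb E|\boldsymbol V_i|^q\le C$ for some $q\in(1,2]$. If $0<\varepsilon<(q-1)/3$, then for all $n$ larger than a constant depending only on $\eta,q,C,\varepsilon$,*
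$$\mathbb P\Big(\exists j:\ \sum_{i\le j}\boldsymbol V_i\ge n,\ \max_{i\le j}\boldsymbol V_i\le\varepsilon n\Big)\le n^{-3}.$$

*Proof.* Take $\lambda=3(\log n)/n$. The inequality $e^x\le1+x+|x|^qe^{x^+}$ gives
$$\mathbb E\big[e^{\lambda\boldsymbol V_i};\boldsymbol V_i\le\varepsilon n\big]\le1-\lambda\eta+C\lambda^qn^{3\varepsilon}\le1$$
for large $n$. So $\prod_{i\le j}e^{\lambda\boldsymbol V_i}\mathbf 1_{\{\boldsymbol V_i\le\varepsilon n\}}$ is a non-negative supermartingale. The maximal inequality bounds the probability by $e^{-\lambda n}=n^{-3}$. ∎
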